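\documentclass{amsart}
\usepackage{amssymb}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\tr{\operatorname{tr}}
\newcommand\dev[1]{[\![#1]\!]}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\begin{document}
\title{Spectral gaps in self-similar branched groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E08, 20E18, 20C15, 05C48}

\begin{abstract}
We prove that the finite quotients of a self-similar branched group have
Cayley graphs forming expanders of bounded degree, provided only that the
group has finitely many irreducible representations in each degree.

For finitely generated groups this condition is also necessary, and
expansion is obtained by adding a single element of the profinite completion
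to an arbitrary finite generating set.

In particular, the finite quotients of the Grigorchuk and Gupta--Sidki groups
are expanding families, and so are the iterated wreath products of any perfect
transitive permutation group. Haar measure is the only invariant mean on the
corresponding profinite groups.
\end{abstract}
\maketitle

\section{Introduction}
For a group $G$, let $r_n$ count the irreducible representations
$G\to\mathrm{GL}_n(\C)$ up to equivalence. One calls $G$ \emph{rigid} when
every $r_n$ is finite, and records the growth of these numbers in the
representation zeta function $\zeta_G(s)=\sum r_nn^{-s}$. The classical cause
of rigidity is a spectral gap: representations that keep a definite distance
from one another cannot be numerous. This article is about the opposite
implication.

For a sequence $Y=(y_1,\dots,y_k)$ in a finite group $\Gamma$, put
\[\lambda(Y)=\max_{\rho\ne1}\Big\|\frac1k\sum_{t=1}^k\rho(y_t)\Big\|,\]
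the maximum being over the non-trivial irreducible unitary representations of
$\Gamma$, and being $0$ if there are none. We call $Y$ \emph{expanding} if
$\lambda(Y)\le\frac14$. A family of finite groups is \emph{expanding} if its
members contain expanding sequences of bounded length. The constant $\frac14$
is immaterial. By Lemma~\ref{lem:amplify}, a family is expanding exactly when
its members have Cayley graphs of bounded degree with a uniform spectral gap.

A profinite group has a \emph{spectral gap} with respect to a finite subset
$\Sigma$ if there is $\epsilon>0$ such that, in every non-trivial continuous
irreducible unitary representation, every unit vector is moved at least
$\epsilon$ by some element of $\Sigma$.

\subsection{Self-similar branched groups}
These are groups $G$ that embed in a wreath product $G\wr_XQ$ in such a way
that the image of some finite-index normal subgroup $K$ contains $K^X$; see
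Definition~\ref{def:ss}. Bartholdi~\cite[Theorem~A]{B} showed that such a
group is rigid if and only if $K/[K,K]$ is finite, and that $\zeta_G$ then has
a finite abscissa of convergence. We show that the same finiteness condition
forces a spectral gap.

\begin{mainthm}\label{thm:main}
Let $G$ be a self-similar group, branched over $K$, and let $\overline G$ be
its profinite completion. Assume that $G$ is rigid, that is, that $K/[K,K]$ is
finite. Then:
\begin{enumerate}
\item the finite quotients of $G$ form an expanding family, and $\overline G$
  has a spectral gap with respect to some finite subset;
\item if a finite set $S$ generates $G$, then $\overline G$ has a spectral gap
  with respect to $S\cup\{y\}$ for a dense set of elements $y\in\overline G$;
\item the Haar integral is the only left-invariant mean on
  $L^\infty(\overline G)$.
\end{enumerate}
Conversely, if $G$ is finitely generated and its finite quotients form an
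expanding family, then $G$ is rigid.
\end{mainthm}

Among finitely generated self-similar branched groups, therefore, rigidity,
polynomial representation growth and expansion are the same property. It holds
for all such groups that are torsion or just infinite.

Self-similarity serves only to make certain constants uniform. What the proof
uses is a \emph{branching system}: a group $K$ acting on the $d$-regular rooted
tree, with a subgroup $K_v$ at each vertex, subject to bounds given by two more
parameters $j$ and $M$ (Definition~\ref{def:system}). We write $K[n]$ for the
product of the $K_v$ over the $n$th level.

\def\themainthm{A$'$}
\begin{mainthm}\label{thm:system}
For all $d,j,M$ there is a number $s$ such that, for every branching system
with parameters $(d,j,M)$ and every $n$, the finite group $K/K[n]$ contains an
expanding sequence of length at most $s$.
\end{mainthm}

\subsection{Historical background}
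Two general obstructions to expansion are known. Lubotzky and Weiss~\cite{LW}
showed that in an expanding family the abelianization of a subgroup has order
at most exponential in its index. De la Harpe, Robertson and
Valette~\cite{HRV} showed that $r_n\le\exp(O(n^2))$, and Jezernik~\cite{J} has
lowered this to $\exp(O(n\log n))$. Sabatini has asked whether, for boundedly
generated groups, these are the only obstructions; as reported in~\cite{J},
that question is open. Theorem~\ref{thm:main} answers it positively for the
finite quotients of a finitely generated self-similar branched group.

Expansion was established for the non-abelian finite simple groups
in~\cite{Ksym,KLN,BGT}. Families of groups with long composition series have
mostly been obtained from arithmetic or from property~(T), as in~\cite{EJ}.
Meshulam and Wigderson~\cite{MW} used bounds on $r_n$ together with the zig-zag
product of~\cite{ALW} to treat certain towers of soluble groups, with a slowly
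growing number of generators.

The closest earlier result is due to Rozenman, Shalev and
Wigderson~\cite{RSW}. They proved that the iterated wreath products of the
alternating group $A_d$ form an expanding family when $d$ is large enough. As
far as we know, expansion was not known for the iterated wreath products of
$A_5$, nor for the quotients of the Grigorchuk and Gupta--Sidki groups. The
representation zeta functions of all these groups are studied in~\cite{BH,B}.

\subsection{What is new}
We take from~\cite{RSW} the shape of the induction. An expanding sequence for
the groups $K_v$ at a deep level is stored in the coordinates of a few
elements. These elements, with a few more, give a weak spectral gap for $K$.
The gap is then amplified, and the result must be short enough to be stored in
turn.

The argument of~\cite{RSW} needs a complement $A_d$ to the base group, which is
highly transitive and already known to expand. It also needs every element to
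be a commutator. A branched group need have none of these properties, and we
replace them as follows.

First, in \S\ref{ss:switches} we show that $O(m)$ generators control an
independent random choice at each vertex of level $m$, with a loss that is an
arbitrarily small power of the size of the level. The Fourier analysis behind
this is in the spirit of the work of Shalom~\cite{S} and Kassabov~\cite{Kuni}
on elementary matrices over rings.

Second, stored elements are carried from one vertex to another along long
cycles of a single element. This requires no splitting and no torsion.

Third, Lemma~\ref{lem:three} removes the need for commutator width. It is a
form of what quantum information theory calls monogamy of entanglement.

The classification of finite simple groups is not used.

\section{Illustrations}
Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$. We identify the set $X^*$
of words over $X$ with a rooted tree, whose $n$th level is $X^n$.

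\begin{defn}\label{def:ss}
A \emph{self-similar group} is a group $G$ with an injective homomorphism
$\psi\colon G\to G\wr_XQ=G^X\rtimes Q$, where $Q$ is a permutation group of a
finite set $X$ with $\#X\ge2$. Iterating $\psi$ gives embeddings $\psi^n$ of
$G$ in wreath products with base $G^{X^n}$, and hence an action of $G$ on
$X^*$. We require this action to be transitive on each level. The group is
\emph{branched over} $K$ if $K$ is a normal subgroup of finite index and
$\psi(K)\ge K^X$.
\end{defn}

Transitivity follows from the standing assumptions of~\cite{B}. The action
need not be faithful.

\subsection{The Grigorchuk group}
This is the infinite $2$-group generated by the automorphisms of $\{1,2\}^*$
with
\[\psi(a)=(1,1)(1\,2),\quad\psi(b)=(a,c),\quad\psi(c)=(a,d),\quad\psi(d)=(1,b).\]
It is generated by the involutions $a,b,c$, and is branched over the normal
closure $K$ of $[a,b]$; see~\cite{B}. As $K$ is a finitely generated torsion
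group, $K/[K,K]$ is finite. So there is $y\in\overline G$ such that the Cayley
graphs of all finite quotients of $G$, with respect to $a,b,c,y^{\pm1}$, are
expanders.

No finite subset of $G$ itself has this property. Indeed $G$ has
subexponential growth~\cite{G}, hence is amenable, and infinitely many finite
quotients of an amenable group never expand with respect to a fixed generating
set~\cite{LW}.

\subsection{The Gupta--Sidki groups}
For an odd prime $p$, the group $G_p$ of~\cite{GS} is generated by the rooted
$p$-cycle $a$ and the element $t$ with $\psi(t)=(a,a^{-1},1,\dots,1,t)$. It is
an infinite $p$-group, branched over its derived subgroup~\cite{B}. Its finite
quotients are therefore expanders with respect to three generators $a,t,y$.

\subsection{Wreath products}
Let $Q_1,Q_2,\dots$ be perfect transitive permutation groups of a set $X$ of
size $d\ge5$. Let $K$ be the group of automorphisms of $X^*$ that have a label
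in $Q_{|v|+1}$ at each vertex $v$, almost all labels being trivial. Let $K_v$
consist of the elements whose labels are trivial outside $vX^*$. Each $K_v$ is
generated by perfect groups, so is perfect, and we have a branching system with
parameters $(d,1,d!)$. By Theorem~\ref{thm:system}, all the groups
\[K/K[n]=Q_n\wr\cdots\wr Q_1\]
form a single expanding family, with constants depending only on $d$.
Perfectness cannot be dropped, since the iterated wreath products of a
non-perfect group are not boundedly generated.

\section{Expanding sequences}
From now on representations are unitary and finite-dimensional, with finite
image. We write $P_H$ for the orthogonal projection onto the $H$-invariant
vectors, and for a vector $\xi$ we put
\[|g|_\xi=\|g\xi-\xi\|.\]
Then $|g^{-1}|_\xi=|g|_\xi$ and $|gh|_\xi\le|g|_\xi+|h|_\xi$. If $P$ is an
orthogonal projection commuting with $g$, then $|g|_{P\xi}\le|g|_\xi$.

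If $(y_t)$ is an expanding sequence in $\Gamma$ and $\E_t$ denotes the average
over $t$, then
\begin{equation}\label{eq:gap}
\|\xi-P_\Gamma\xi\|\le\tfrac43\,\E_t|y_t|_\xi .
\end{equation}
The next lemma is a converse with polynomial cost. It is the derandomized
squaring of Rozenman and Vadhan~\cite{RV}, and we include the proof.

\begin{lem}\label{lem:amplify}
There is an absolute constant $\kappa$ with the following property. Let
$\Sigma$ be a non-empty subset of a finite group $\Gamma$ and let
$\Lambda\ge1$. Assume that
$\|\xi-P_\Gamma\xi\|\le\Lambda\max_{\sigma\in\Sigma}|\sigma|_\xi$ for every
vector $\xi$ of every representation. Then $\Gamma$ contains an expanding
sequence of length at most $(16\Lambda\#\Sigma)^\kappa$.
\end{lem}

\begin{proof}
List the elements of $\Sigma$ and their inverses, and add copies of $1$ until
the length is a square between $4\#\Sigma$ and $16\#\Sigma$. In a non-trivial
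irreducible representation the average $T$ of this sequence is a positive
operator, and
\[\langle(1-T)\xi,\xi\rangle\ge\frac1{16\#\Sigma}\sum_{\sigma\in\Sigma}|\sigma|_\xi^2
\ge\frac{\|\xi\|^2}{16\Lambda^2\#\Sigma}.\]
So this sequence has $1-\lambda\ge1/(16\Lambda^2\#\Sigma)$.

On every square number of vertices there is an $8$-regular multigraph whose
second eigenvalue is at most $5\sqrt2$, by Margulis and Gabber--Galil;
see~\cite[\S8]{HLW}. Add eight loops at each vertex and take a fixed power.
This gives a square $D$ such that every set $I$ of square cardinality carries a
$D$-regular multigraph whose normalized adjacency matrix is
\[A=\tfrac{99}{100}A_0+\tfrac1{100}A_1,\]
where all entries of $A_0$ equal $1/\#I$ and $\|A_1\|\le1$.

Given $Y=(y_i)_{i\in I}$, let $Y'$ consist of the products $y_iy_k$ over all
directed edges $(i,k)$. Its length $D\#I$ is again a square. Its average in a
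representation $\rho$ is $\frac1{\#I}\sum_{i,k}A_{ik}\rho(y_i)\rho(y_k)$. Here
$A_0$ contributes the square of the average of $Y$, and $A_1$ contributes an
operator of norm at most $1$. Hence
\[\lambda(Y')\le\tfrac{99}{100}\lambda(Y)^2+\tfrac1{100}.\]
As long as $\lambda(Y)>\frac14$, this multiplies $1-\lambda$ by at least $1.2$.
An expanding sequence is thus reached after at most
$1+\log_{1.2}(16\Lambda^2\#\Sigma)$ steps, each of which multiplies the length
by $D$.
\end{proof}

\section{Commuting subgroups}
In this section $(A_b)_{b\in B}$ is a finite family of pairwise commuting
subgroups of a group, of which a representation and a vector $\xi$ are given.

By \emph{random signs} we mean independent variables $\varepsilon_b$ taking the
values $1,0,-1$ with probabilities $\frac14,\frac12,\frac14$. For a family
$a=(a_b)$ with $a_b\in A_b$, put
\[a^\varepsilon=\prod_b a_b^{\varepsilon_b},\qquad
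\dev a_\xi=\big(\E|a^\varepsilon|_\xi^2\big)^{1/2}.\]
Choose an orthonormal basis of joint eigenvectors $e$, with
$a_be=\exp(i\theta_b(e))e$. Since
$\E\exp(i\varepsilon_b\theta)=\cos^2(\theta/2)$, we have
\begin{equation}\label{eq:fourier}
\dev a_\xi^2=2\sum_e|\langle\xi,e\rangle|^2
\Big(1-\prod_b\cos^2\frac{\theta_b(e)}2\Big).
\end{equation}
In particular, $\dev a_\xi$ does not increase when some of the $a_b$ are
replaced by $1$.

\subsection{Isolating one coordinate}
Let $N_b$ be a normal subgroup of $A_b$, and let $N=\prod_bN_b$. Order $B$, and
put
\[\Pi_b=(1-P_{N_b})\prod_{b'<b}P_{N_{b'}}.\]
These are mutually orthogonal projections. They commute with all the $A_{b'}$,
their sum is $1-P_N$, and $P_{N_b}\Pi_b=0$.

\begin{lem}\label{lem:local}
Let $g_b\in A_b$ be independent random elements, each equal to $1$ with
probability at least $\frac12$, and let $g=\prod_bg_b$. Then
\[\sum_b\E|g_b|_{\Pi_b\xi}^2\le8\,\E|g|_\xi^2.\]
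\end{lem}

\begin{proof}
Fix $b$ and put $\eta=\Pi_b\xi$. Let $g'$ be obtained from $g$ by replacing
$g_b$ with an independent copy $g_b'$. When $g_b'=1$ we have
$g_b=g(g')^{-1}$. Therefore
\[\tfrac12\E|g_b|_\eta^2\le2\,\E|g|_\eta^2+2\,\E|g'|_\eta^2=4\,\E|g|_\eta^2.\]
Sum over $b$, using $\sum_b|g|_{\Pi_b\xi}^2\le|g|_\xi^2$.
\end{proof}

\subsection{Repeating a pattern}
Suppose that the index set is divided into blocks of equal size. Then one may
use the same random pattern in every block, and switch whole blocks on and off
independently. The loss does not depend on the size of the blocks.

\begin{lem}\label{lem:pattern}
Let $a=(a_{b,u})_{(b,u)\in B\times U}$ be a family of commuting elements. For
$\varepsilon\in\{1,0,-1\}^U$ let $p(\varepsilon)$ be the family indexed by $B$
with $p(\varepsilon)_b=\prod_ua_{b,u}^{\varepsilon_u}$. Then, for random signs
$\varepsilon$,
\[\dev a_\xi^2\le6\,\E\dev{p(\varepsilon)}_\xi^2.\]
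\end{lem}

\begin{proof}
By~\eqref{eq:fourier} it is enough to consider one joint eigenvector, with
angles $\theta_{b,u}$. Put
\[\varphi_b=\sum_u\varepsilon_u\theta_{b,u},\qquad
Z_b=\sin^2\frac{\varphi_b}2,\qquad
c_b=\prod_u\cos^2\frac{\theta_{b,u}}2,\qquad w=1-\prod_bc_b.\]
We must show that $\E\big[1-\prod_b(1-Z_b)\big]\ge w/6$.

We have $\E\cos\varphi_b=c_b$, so $\E Z_b=(1-c_b)/2$. We claim that
$\E Z_b^2\le4(\E Z_b)^2$. If $c_b\le\frac12$, this follows from
$Z_b^2\le Z_b$. Otherwise all the $\cos\theta_{b,u}$ are positive, and
$\cos\theta\le\cos^4(\theta/2)$ gives
$\E\cos2\varphi_b=\prod_u\cos^2\theta_{b,u}\le c_b^4$. Then
\[\E Z_b^2=\frac{3-4c_b+\E\cos2\varphi_b}8
\le\frac{(1-c_b)^2(3+2c_b+c_b^2)}8\le3(\E Z_b)^2.\]

Let $Z=\sum_bZ_b$. Minkowski's inequality gives $\E Z^2\le4(\E Z)^2$, and
$\E Z\ge w/2$. We may assume $w>0$. Now
$1-\prod_b(1-Z_b)\ge1-e^{-Z}\ge Z/(1+Z)$, and by the Cauchy--Schwarz inequality
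\[\E\frac Z{1+Z}\ge\frac{(\E Z)^2}{\E Z+\E Z^2}\ge\frac{\E Z}{1+4\,\E Z}
\ge\frac{w/2}{1+2w}\ge\frac w6.\qedhere\]
\end{proof}

\subsection{Three commuting groups}
\begin{lem}\label{lem:three}
Let $\Gamma,\Gamma_1,\Gamma_2$ be pairwise commuting finite groups of unitary
operators. Let $(y_t)$ be an expanding sequence in $\Gamma$, and let
$u_t\in\Gamma_1$ and $v_t\in\Gamma_2$ be arbitrary. Then every vector $\eta$
satisfies
\[\|\eta-P_{[\Gamma,\Gamma]}\eta\|^2\le200^2\;
\E_t\big(\|y_t\eta-u_t\eta\|^2+\|y_t\eta-v_t\eta\|^2\big).\]
\end{lem}

\begin{proof}
The isotypic components of $\Gamma\times\Gamma_1$ are preserved by all three
groups, and both sides are additive over them. We may thus assume that the
space is $V\otimes V_1\otimes W$, with the three groups acting on the three
factors and with $V$ irreducible. If $n=\dim V$ is $1$, the left side vanishes.
So let $n\ge2$ and $\|\eta\|=1$, and call $\epsilon^2$ the average on the
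right. We must show that $\epsilon\ge1/200$.

Let $\sigma$ be the partial trace over $W$ of the projection onto $\C\eta$. The
vector $v_t\eta$ gives the same operator $\sigma$, while $y_t\eta$ gives
$y_t\sigma y_t^{-1}$. Hence, in the trace norm,
\[\|y_t\sigma y_t^{-1}-\sigma\|_1\le2\|y_t\eta-v_t\eta\|.\]
Put $r=\sigma^{1/2}$, a unit vector for the Hilbert--Schmidt norm. The
Powers--St\o rmer inequality~\cite{PS} states that
$\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1$ for positive operators $A,B$. It gives
\[\E_t\|y_try_t^{-1}-r\|_2\le\sqrt{2\epsilon}.\]
Let $r_0$ be the average of the $\Gamma$-conjugates of $r$. By Schur's lemma
$r_0=1\otimes\beta$, with $\beta\ge0$ and $n\tr\beta^2\le1$.
By~\eqref{eq:gap}, $\|r-r_0\|_2\le\frac43\sqrt{2\epsilon}$.

Let $\chi$ be the character of $V$, and let $U_t=y_t^{-1}\otimes u_t$. Then
\[1-\tfrac12\|y_t\eta-u_t\eta\|^2=\operatorname{Re}\tr(U_tr^2)
\le|\tr(U_tr_0^2)|+2\|r-r_0\|_2\le\frac{|\chi(y_t)|}n+\frac83\sqrt{2\epsilon}.\]
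Now $\E_t|\chi(y_t)|^2$ is the trace of the average of the $y_t$ on
$V\otimes V^*$. It is therefore at most $1+(n^2-1)/4\le7n^2/16$. Averaging over
$t$, we get
\[1-\frac{\epsilon^2}2\le\frac{\sqrt7}4+\frac83\sqrt{2\epsilon}.\]
This fails for $\epsilon\le1/200$.
\end{proof}

\section{Branched groups}
\begin{defn}\label{def:system}
Let $X$ be a set of size $d\ge2$, and let $j,M\ge1$ be integers. A
\emph{branching system with parameters $(d,j,M)$} consists of a group $K$
acting on the rooted tree $X^*$, and of subgroups $K_v$ for $v\in X^*$, with
$K_\emptyset=K$. Writing $K_v[n]=\langle K_{vu}:u\in X^n\rangle$, we require
for all $v$ that:
\begin{enumerate}
\item $gK_vg^{-1}=K_{gv}$ for $g\in K$, and $K_v[1]\le K_v$;
\item $K_v$ fixes $v$ and every vertex outside $vX^*$, and commutes with $K_w$
  whenever neither of $v,w$ is a prefix of the other;
\item $K_v[1]$ has index at most $M$ in $K_v$;
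\item $K_v[j]\le[K_v,K_v]$;
\item every orbit of $K_v$ on $vX^j$ has at least three elements.
\end{enumerate}
\end{defn}

The subgroup $K_v[n]$ is normal and of finite index in $K_v$. For fixed $v$,
the groups $K_{vu}$ form a branching system in $K_v$ with the same parameters.

We shall use the familiar double commutator identity. If $\alpha,\beta$ lie in
a subgroup $A$ that commutes with $gAg^{-1}$, then
\begin{equation}\label{eq:double}
[[\alpha,g],\beta]=[\alpha,\beta],
\end{equation}
because $[\alpha,g]$ is the product of $\alpha$ and an element of $gAg^{-1}$.

\subsection{The self-similar case}
Let $G$ be self-similar and branched over $K$, with $K/[K,K]$ finite. Then $G$
is also branched over $L=[K,K]$. For $v\in X^n$, let $K_v$ and $L_v$ be the
preimages under $\psi^n$ of the copies of $K$ and $L$ in coordinate $v$. Thus
$L_v=[K_v,K_v]$, and $gL_vg^{-1}=L_{gv}$ for all $g\in G$.

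\begin{prop}\label{prop:system}
The groups $L_v$ form a branching system in $L$, for suitable parameters. Every
normal subgroup of finite index in $G$ contains $L[n]$ for some $n$.
\end{prop}

\begin{proof}
Let $N$ be a normal subgroup of $G$ containing an element $g$ that moves a
vertex $v$. Applying~\eqref{eq:double} with $A=K_v$ gives $L_v\le N$. By
transitivity, $N$ contains $L[n]$ for all $n\ge|v|$. A subgroup of finite index
acts non-trivially on $X^*$, so the second claim follows.

Conditions (1) and (2) are clear. Each $L_v$ is a copy of $L$, so the other
conditions need only be checked at the root. Condition (3) holds because $L^X$
has finite index in $G\wr_XQ$. The orbits of $L$ on $X^j$ have size at least
$d^j/[G:L]$, which gives (5) for large $j$. Finally, take $g\in L$ moving a
vertex $v$, and $h\in L_v$ acting non-trivially on the tree. Then $[h,g]$ acts
non-trivially. The first paragraph, with $N=[L,L]$, now gives (4) for large
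$j$.
\end{proof}

\subsection{Switches}
Consider any branching system with parameters $(d,j,M)$, and put
\[\ell=2j,\qquad q=M^{1+d+\dots+d^{\ell-1}}.\]
The group $K_v/K_v[\ell]$ has order at most $q$, so each element of its derived
subgroup is a product of $q$ commutators. By (4) we may therefore choose a
transversal $F_v$ for $K_v[\ell]$ in $[K_v,K_v]$ such that
\begin{equation}\label{eq:F1}
\#F_v\le q,\text{ and each element of $F_v$ is a product of $q$ commutators in $K_v$.}
\end{equation}
The group $K_v[\ell]$ acts trivially on $vX^\ell$. The group $K_v[j]$ lies in
$[K_v,K_v]$, and by (5) its orbits on $vX^\ell$ have size at least three. Hence
\begin{equation}\label{eq:F2}
\text{for each $w\in vX^\ell$ there are $a,a'\in F_v$ with $w,aw,a'w$ distinct.}
\end{equation}

\subsection{Long cycles}
The following argument is of the kind used by Ab\'ert and Vir\'ag~\cite{AV} to
study random automorphisms of trees.

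\begin{lem}\label{lem:cycles}
Let $m$ be a positive multiple of $2j$. There are $dm$ elements of $K$ such
that each $b\in X^m$ lies, for at least one of them, in a cycle of length at
least $2^{m/2j}$.
\end{lem}

\begin{proof}
Fix $b$, let $b_i$ be its prefix of length $ij$, and choose $\tau$ uniformly in
$K/K[m]$. For $i<m/j$, condition on the class of $\tau$ modulo $K[ij]$. Then
$\tau=\tau_0\prod_{v\in X^{ij}}k_v$, where $\tau_0$ is fixed and the $k_v$ are
independent and uniform in $K_v/K_v[m-ij]$.

The length $r$ of the cycle of $b_i$ is determined by $\tau_0$. We have
$\tau^rb_{i+1}=gk_{b_i}b_{i+1}$, where $g$ depends only on $\tau_0$ and on the
$k_v$ with $v\ne b_i$. By (5), $\tau^r$ moves $b_{i+1}$ with probability at
least $\frac12$. When it does, the cycle of $b_{i+1}$ has length at least $2r$.

The number of such doublings thus dominates a binomial variable with parameters
$(m/j,\frac12)$, and is at least $m/2j$ with probability at least $\frac12$.
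Since $d^m2^{-dm}<1$, some choice of $dm$ independent elements works for every
$b$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:system}}
We begin with Theorem~\ref{thm:system}. The letter $C$ denotes various
constants depending only on $(d,j,M)$. In \S\ref{ss:close} we choose an integer
$J\ge\ell$, and then a large multiple $m$ of $2j$, both depending only on
$(d,j,M)$. Put
\[s=2^{m/2j-1}.\]
We prove by induction on $n$ that, for every branching system with these
parameters, $K/K[n]$ contains an expanding sequence of length at most $s$. This
is trivial for $n=0$, so let $n\ge1$.

We shall construct a set $\Sigma=\Sigma_1\cup\Sigma_2\cup\Sigma_3$ in $K$ whose
image in $K/K[n]$ satisfies the hypothesis of Lemma~\ref{lem:amplify}. To check
this, we take a vector $\xi$ in a representation of $K/K[n]$. We drop the
subscript from $|g|_\xi$ and $\dev a_\xi$, and write
\[\delta=\max_{\sigma\in\Sigma}|\sigma|.\]
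The set $\Sigma$ will not depend on the representation or on $\xi$.

\subsection{Independent switches}\label{ss:switches}
Let $H_i$ be the maximum of $\dev a$ over all families $a=(a_b)_{b\in X^i}$
with $a_b\in F_b$. Enumerate each $F_b$, with repetitions, as
$f_{b,1},\dots,f_{b,q}$. We call the $q$ families $(f_{b,k})_{b\in X^i}$
\emph{standard}.

Any family with $a_b\in F_b$ is a product of $q$ families with disjoint
supports, each obtained from a standard one by replacing some entries with $1$.
By the triangle inequality and the remark after~\eqref{eq:fourier}, $H_i$ is at
most the sum of $\dev a$ over the $q$ standard families.

\begin{prop}\label{prop:switches}
Let $C_1=1+30q^2d^\ell$. There is a set $\Sigma_1\subseteq K$, of size at most
$2q^2d^\ell3^{d^J}(m+j+1)$, such that
\[\delta+H_i\le C_1^{1+i/J}\delta\qquad(0\le i\le m+j).\]
\end{prop}

The point is that $C_1$ does not depend on $J$.

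\begin{proof}
For $i<J$, put into $\Sigma_1$ all possible values of $a^\varepsilon$, for all
standard families $a$ of level $i$. Then $H_i\le q\delta$. It remains to
arrange that $\delta+H_{i+J}\le C_1(\delta+H_i)$ whenever $i+J\le m+j$.

Let $a$ be a standard family of level $i+J$, regarded as indexed by
$X^i\times X^J$. Fix a pattern $\varepsilon\in\{1,0,-1\}^{X^J}$, and let
$p=p(\varepsilon)$ be as in Lemma~\ref{lem:pattern}. A product of commutators
taken in pairwise commuting groups is a single commutator. So
by~\eqref{eq:F1} we may write, for each $b\in X^i$,
\[p_b=\prod_{u\in X^\ell}\prod_{h=1}^q[\alpha_{b,u,h},\beta_{b,u,h}],
\qquad\alpha_{b,u,h},\,\beta_{b,u,h}\in K_{bu}.\]
Put the elements $\alpha_{u,h}=\prod_b\alpha_{b,u,h}$ and
$\beta_{u,h}=\prod_b\beta_{b,u,h}$ into $\Sigma_1$. Doing this for all $a$ and
$\varepsilon$ adds at most $2q^2d^\ell3^{d^J}$ elements for each level.

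For $u\in X^\ell$, use~\eqref{eq:F2} to choose a family
$x_u=(x_{u,b})_{b\in X^i}$ such that $x_{u,b}\in F_b$ moves $bu$. Let $\omega$
be random signs indexed by $X^i$. Their support $R=\{b:\omega_b\ne0\}$ is a
uniformly random subset of $X^i$. Applying~\eqref{eq:double} in each $K_b$, we
obtain
\[p_R:=\prod_{b\in R}p_b
=\prod_{u\in X^\ell}\prod_{h=1}^q\big[[\alpha_{u,h},x_u^\omega],\beta_{u,h}\big].\]
Each factor moves $\xi$ by at most $6\delta+4|x_u^\omega|$. Hence
\[\big(\E|p_R|^2\big)^{1/2}\le qd^\ell(6\delta+4H_i).\]
If $R'$ is an independent copy of $R$, then $p_Rp_{R'}^{-1}$ has the same law
as $p^\omega$. So $\dev p\le12qd^\ell(\delta+H_i)$ for every pattern.
Lemma~\ref{lem:pattern} now gives $\dev a\le30qd^\ell(\delta+H_i)$. Summing
over the $q$ standard families completes the proof.
\end{proof}

\subsection{The upper levels}
Write $P_i=P_{K[ij]}$. These projections commute with $K$ and increase with
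$i$, and $P_0=P_K$. Let $\Sigma_2$ be a transversal for $K[j]$ in $K$. On the
image of $P_1$, the projection $P_0$ is the average over $\Sigma_2$. Therefore
\begin{equation}\label{eq:top}
\|(P_1-P_0)\xi\|\le\delta.
\end{equation}

Now let $i\ge1$ and $\eta=P_{i+1}\xi$. Form the projections $\Pi_b$ for
$b\in X^{(i-1)j}$, with $A_b=K_b$ and $N_b=[K_b,K_b]$. The vector $\Pi_b\eta$
is invariant under $K_b[\ell]$ and is killed by $P_{N_b}$. Its average over
$F_b$ is thus zero, whence
$\|\Pi_b\eta\|\le\max_k|f_{b,k}|_{\Pi_b\eta}$. Moreover
$K[ij]\le\prod_bN_b$, by condition (4). So
\[\|(P_{i+1}-P_i)\xi\|^2\le\sum_b\|\Pi_b\eta\|^2
\le\sum_{k=1}^q\sum_b|f_{b,k}|_{\Pi_b\eta}^2.\]
Apply Lemma~\ref{lem:local} to $\eta$, with $g_b=f_{b,k}^{\varepsilon_b}$. As
$\dev a_\eta\le\dev a_\xi$ for every family $a$, we get
\begin{equation}\label{eq:layer}
\|(P_{i+1}-P_i)\xi\|^2\le16q\,H_{(i-1)j}^2.
\end{equation}

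\subsection{The lower levels}
Let $n'=\max(n-m-\ell,0)$, so that $n'<n$. For $w\in X^{m+\ell}$, the group
$K_w[n']$ acts trivially in every representation of $K/K[n]$. By induction,
$K_w$ contains a sequence $Y_w$ of length at most $s$ that is expanding modulo
$K_w[n']$. We now store these sequences.

Let $\tau$ be one of the $dm$ elements given by Lemma~\ref{lem:cycles}, and put
$\tau^{2^i}$ into $\Sigma_3$ for $0\le i<m$. Call a cycle of $\tau$ on $X^m$
\emph{long} if its length $r$ is at least $2s$. On each long cycle mark two
vertices, $b^{(0)}$ and $b^{(1)}=\tau^{\lfloor r/2\rfloor}b^{(0)}$. For
$\iota\in\{0,1\}$ and $u\in X^\ell$, put into $\Sigma_3$ the element
\[y=y(\tau,\iota,u)=\prod_{\text{long cycles}}\ \prod_{i=0}^{r-1}\tau^iy_i\tau^{-i},\]
where on each cycle $(y_i)_{i\ge0}$ is the periodic repetition of $Y_w$, for
$w=b^{(\iota)}u$. The factors lie in groups $K_b$ with distinct $b\in X^m$, so
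they commute. There are at most $2d^{\ell+1}m$ such elements $y$.

We say that $y$ \emph{serves} the vertices $\tau^kw$ with $0\le k\le r-s$, on
each long cycle. A given $y$ serves at most one vertex below each $b\in X^m$.
Every vertex of $X^{m+\ell}$ is served by some $y$. Indeed its prefix of length
$m$ lies on a long cycle of some $\tau$. It is then of the form
$\tau^kb^{(\iota)}$ with $0\le k\le r/2\le r-s$, and it remains to choose $u$.

Fix $y$. For $0\le t<s$, write
\[z_t=\tau^{-t}y\tau^t=\prod_{b\in X^m}z_{t,b},\qquad z_{t,b}\in K_b,\]
the factors being the conjugates of those of $y$. Since $\tau^t$ is a product
of at most $m$ elements of $\Sigma_3$, we have $|z_t|\le(2m+1)\delta$.

If $y$ serves the vertex $v=\tau^kw$ below $b$, then
$z_{t,b}=\tau^ky_{k+t}\tau^{-k}\in K_v$. As $t$ varies, this runs periodically
through the sequence $\tau^kY_w\tau^{-k}$, which is expanding in the image of
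$K_v$. If that sequence has length $s'$, each of its terms is met at least
$\lfloor s/s'\rfloor\ge s/2s'$ times. Averages of non-negative functions over
the sequence are therefore at most twice the averages $\E_t$ over $0\le t<s$.

By~\eqref{eq:F2}, choose $a_b,a_b'\in F_b$ such that $v,a_bv,a_b'v$ are
distinct. If $y$ serves no vertex below $b$, choose $a_b,a_b'\in F_b$
arbitrarily. We apply Lemma~\ref{lem:three} to the images of $K_v$, $K_{a_bv}$
and $K_{a_b'v}$, taking for $u_t$ and $v_t$ the conjugates of $z_{t,b}$ by
$a_b$ and $a_b'$. Since $\|z_{t,b}\eta-u_t\eta\|=|[z_{t,b},a_b]|_\eta$, and
likewise for $v_t$, every vector $\eta$ satisfies
\begin{equation}\label{eq:served}
\|\eta-P_{[K_v,K_v]}\eta\|^2\le2\cdot200^2\,
\E_t\Big(|[z_{t,b},a_b]|_\eta^2+|[z_{t,b},a_b']|_\eta^2\Big).
\end{equation}

Now form the projections $\Pi_b$ for $b\in X^m$, with $A_b=K_b$ and
$N_b=\prod_{v\in bX^\ell}[K_v,K_v]$. For random signs $\varepsilon$, the
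commutator $[z_t,a^\varepsilon]$ is the product of the independent elements
$[z_{t,b},a_b^{\varepsilon_b}]\in K_b$. Each of these is trivial with
probability at least $\frac12$, and equals $[z_{t,b},a_b]$ with probability at
least $\frac14$. Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:sum}
\sum_b|[z_{t,b},a_b]|_{\Pi_b\xi}^2\le32\,\E|[z_t,a^\varepsilon]|^2
\le128(2m+1)^2(\delta+H_m)^2,
\end{equation}
and the same holds for $a'$.

The projections $P_{[K_v,K_v]}$ with $v\in bX^\ell$ commute, and their product
$P_{N_b}$ kills $\Pi_b\xi$. Hence
\[\|\xi-P_N\xi\|^2=\sum_b\|\Pi_b\xi\|^2
\le\sum_b\sum_{v\in bX^\ell}\big\|(1-P_{[K_v,K_v]})\Pi_b\xi\big\|^2,\]
where $N=\prod_bN_b$. We bound each term by~\eqref{eq:served}, using an element
$y$ that serves $v$. We then collect the terms belonging to each $y$, and
apply~\eqref{eq:sum}. Since $N\ge K[m+3j]$ by condition (4), the result is
\begin{equation}\label{eq:bottom}
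\|\xi-P_{K[m+3j]}\xi\|^2\le Cm^3(\delta+H_m)^2.
\end{equation}

\subsection{Closing the induction}\label{ss:close}
We have the orthogonal decomposition
\[\xi-P_K\xi=(\xi-P_{K[m+3j]}\xi)+\sum_{i=0}^{m/j+2}(P_{i+1}-P_i)\xi.\]
The estimates \eqref{eq:top}, \eqref{eq:layer} and~\eqref{eq:bottom} involve
only the $H_i$ with $i\le m+j$. With Proposition~\ref{prop:switches}, they give
\[\|\xi-P_K\xi\|\le Cm^2C_1^{m/J}\,\delta.\]
Moreover $\#\Sigma\le C3^{d^J}m^2$. By Lemma~\ref{lem:amplify}, the group
$K/K[n]$ contains an expanding sequence of length at most
\[\big(C3^{d^J}m^4\big)^\kappa\,C_1^{\kappa m/J}.\]
Choose $J\ge\ell$ so that $C_1^{\kappa/J}\le2^{1/4j}$. Then choose the multiple
$m$ of $2j$ so large that $(C3^{d^J}m^4)^\kappa\le2^{m/4j-1}$. Neither choice
depends on $n$ or on the branching system, and the length is at most
$2^{m/2j-1}=s$. This proves Theorem~\ref{thm:system}.

\subsection{Proof of Theorem~\ref{thm:main}}
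We use the branching system $(L_v)$ of Proposition~\ref{prop:system}. Every
finite quotient of $G$ is a quotient of some $G/L[n]$, so
$\overline G=\varprojlim G/L[n]$.

\emph{Part (1).} Let $\Sigma$ consist of an expanding sequence in $L/L[n]$ and
a transversal for $L$ in $G$, and let $\delta=\max_{\Sigma}|\sigma|_\xi$. Then
$\|\xi-P_L\xi\|\le\frac43\delta$ by~\eqref{eq:gap}, and
$\|P_L\xi-P_G\xi\|\le\delta$ as in~\eqref{eq:top}. Theorem~\ref{thm:system} and
Lemma~\ref{lem:amplify} show that the groups $G/L[n]$ have expanding sequences
of bounded length.

One length $k$ occurs for infinitely many $n$. The sets of $k$-tuples in
$\overline G$ that are expanding modulo $L[n]$ are closed, non-empty and
decreasing in $n$. Any tuple in their intersection gives a spectral gap.

\emph{Part (2).} Let $s$ be as in Theorem~\ref{thm:system}, and choose $m$ with
$d^m\ge s$. Fix $b\in X^m$ and $w\in bX^j$, and choose $a,a'\in L_b$ with
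$w,aw,a'w$ distinct. By the same compactness argument, the closure of $L_w$ in
$\overline G$ contains a sequence $(y_1,\dots,y_k)$, with $k\le s$, that is
expanding in the image of $L_w$ in every $G/L[n]$. Choose
$g_1,\dots,g_k\in G$ such that the vertices $g_tb$ are distinct, and put
\[y=\prod_{t=1}^kg_ty_tg_t^{-1}.\]
Then $[g_t^{-1}yg_t,a]=[y_t,a]$, and likewise for $a'$. These commutators are
thus fixed words in $S\cup\{y\}$.

Let $\xi$ be a vector in a continuous representation of $\overline G$, and let
$\delta=\max_{S\cup\{y\}}|\sigma|_\xi$. Lemma~\ref{lem:three} gives
$\|\xi-P_{[L_w,L_w]}\xi\|=O(\delta)$, with a constant independent of $\xi$ and
of the representation. Applying this to $g^{-1}\xi$ for finitely many $g\in G$,
we get the same estimate for every vertex of the level of $w$. The
corresponding projections commute. Hence $\|\xi-P_N\xi\|=O(\delta)$, where
$N=\prod_{v\in X^{m+j}}[L_v,L_v]$.

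The group $N$ is normal in $G$ and contains $L[m+2j]$. It therefore has a
finite transversal consisting of fixed words in $S$, and we conclude that
$\|\xi-P_G\xi\|=O(\delta)$. This is the required spectral gap. For $g\in G$,
the sets $S\cup\{y\}$ and $S\cup\{gy\}$ generate the same group, so $gy$ works
as well. Finally, $Gy$ is dense in $\overline G$.

\emph{Part (3).} By (1) and the Peter--Weyl theorem, a finitely generated
subgroup of $\overline G$ has no almost invariant vectors among the functions
of mean zero in $L^2(\overline G)$. By Rosenblatt~\cite{R}, a
probability-preserving action of a countable group with this property has the
integral as its only invariant mean on $L^\infty$.

\emph{The converse.} This is the argument of Lubotzky and Weiss~\cite{LW}. If
$G$ is finitely generated and $K/[K,K]$ is infinite, then $K$ maps onto $\Z$.
Let $\Gamma$ be the quotient of $G$ by the core of the kernel of $K\to\Z/n\Z$.
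Suppose that $\Gamma$ has an expanding sequence of length at most $s$, where
$s$ does not depend on $n$. Together with a transversal for $K$, the sequence
determines at most $s[G:K]$ Schreier generators of the image of $K$.

When $n$ is large, the pigeonhole principle gives a non-trivial character of
$\Z/n\Z$ whose values on all these generators are within $\frac12$ of $1$. The
induced representation of $\Gamma$ has no non-zero invariant vector. Yet the
unit vector that is constant on the transversal is moved at most $\frac12$ by
every term of the sequence. This contradicts~\eqref{eq:gap}.\qed

\section{Effectivity}
The proof of Theorem~\ref{thm:system} is a recursion. It produces an expanding
sequence for $K/K[n]$ from sequences at depth $n-m-\ell$. The sets $\Sigma_1$
and $\Sigma_2$ and the elements $\tau$ are chosen once, independently of $n$.
Only the stored elements $y(\tau,\iota,u)$ change, and the new sequence
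consists of words in these data. The constants are computable from $(d,j,M)$,
but they are enormous, and we have not tried to reduce them.

The method says nothing about typical generators. In
Theorem~\ref{thm:main}(2), the elements $y$ that give a spectral gap form a
countable union of closed sets. This union is invariant under translation by
the dense subgroup $G$, so its Haar measure is $0$ or $1$. We do not know
which.

\begin{thebibliography}{99}
\bibitem{AV} M.~Ab\'ert and B.~Vir\'ag, \emph{Dimension and randomness in
groups acting on rooted trees}, J. Amer. Math. Soc. \textbf{18} (2005),
157--192.

\bibitem{ALW} N.~Alon, A.~Lubotzky and A.~Wigderson, \emph{Semi-direct product
in groups and zig-zag product in graphs: connections and applications}, 42nd
IEEE Symposium on Foundations of Computer Science (2001), 630--637.

\bibitem{B} L.~Bartholdi, \emph{Representation zeta functions of self-similar
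branched groups}, arXiv:1303.1805.

\bibitem{BH} L.~Bartholdi and P.~de la Harpe, \emph{Representation zeta
functions of wreath products with finite groups}, Groups Geom. Dyn. \textbf{4}
(2010), 209--249.

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{Suzuki groups as
expanders}, Groups Geom. Dyn. \textbf{5} (2011), 281--299.

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for
noncommutative universal lattices}, Invent. Math. \textbf{179} (2010),
303--347.

\bibitem{G} R.~I. Grigorchuk, \emph{On the Milnor problem of group growth},
Dokl. Akad. Nauk SSSR \textbf{271} (1983), 30--33.

\bibitem{GS} N.~Gupta and S.~Sidki, \emph{On the Burnside problem for periodic
groups}, Math. Z. \textbf{182} (1983), 385--388.

\bibitem{HRV} P.~de la Harpe, A.~G. Robertson and A.~Valette, \emph{On the
spectrum of the sum of generators for a finitely generated group}, Israel J.
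Math. \textbf{81} (1993), 65--96.

\bibitem{HLW} S.~Hoory, N.~Linial and A.~Wigderson, \emph{Expander graphs and
their applications}, Bull. Amer. Math. Soc. \textbf{43} (2006), 439--561.

\bibitem{J} U.~Jezernik, \emph{Representation and abelianization growth,
particularly along expanding sequences}, arXiv:2610.37399.

\bibitem{Ksym} M.~Kassabov, \emph{Symmetric groups and expander graphs},
Invent. Math. \textbf{170} (2007), 327--354.

\bibitem{Kuni} M.~Kassabov, \emph{Universal lattices and unbounded rank
expanders}, Invent. Math. \textbf{170} (2007), 297--326.

\bibitem{KLN} M.~Kassabov, A.~Lubotzky and N.~Nikolov, \emph{Finite simple
groups as expanders}, Proc. Natl. Acad. Sci. USA \textbf{103} (2006),
6116--6119.

\bibitem{LW} A.~Lubotzky and B.~Weiss, \emph{Groups and expanders}, Expanding
graphs (Princeton, 1992), DIMACS Ser. Discrete Math. Theoret. Comput. Sci.
\textbf{10}, Amer. Math. Soc., 1993, 95--109.

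\bibitem{MW} R.~Meshulam and A.~Wigderson, \emph{Expanders in group algebras},
Combinatorica \textbf{24} (2004), 659--680.

\bibitem{PS} R.~T. Powers and E.~St\o rmer, \emph{Free states of the canonical
anticommutation relations}, Comm. Math. Phys. \textbf{16} (1970), 1--33.

\bibitem{R} J.~Rosenblatt, \emph{Uniqueness of invariant means for
measure-preserving transformations}, Trans. Amer. Math. Soc. \textbf{265}
(1981), 623--636.

\bibitem{RSW} E.~Rozenman, A.~Shalev and A.~Wigderson, \emph{Iterative
construction of Cayley expander graphs}, Theory Comput. \textbf{2} (2006),
91--120.

\bibitem{RV} E.~Rozenman and S.~Vadhan, \emph{Derandomized squaring of graphs},
APPROX--RANDOM 2005, Lecture Notes in Comput. Sci. \textbf{3624}, Springer,
436--447.

\bibitem{S} Y.~Shalom, \emph{Bounded generation and Kazhdan's property (T)},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{90} (1999), 145--168.
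\end{thebibliography}
\end{document}
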